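\documentclass[12pt]{amsart}
\usepackage{amsfonts,amssymb,a4wide}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\bs}{\backslash}
\newcommand{\abs}[1]{\left|{#1}\right|}
\newcommand{\norm}[1]{\left\|{#1}\right\|}
\newcommand{\sprod}[2]{\left\langle#1,#2\right\rangle}
\newcommand{\WD}{\mathit{WD}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\mch}{\mathcal{A}}
\DeclareMathOperator{\Irr}{Irr}
\DeclareMathOperator{\sqr}{sqr}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\OO}{O}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\GSpin}{GSpin}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
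\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\Lie}{Lie}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\begin{document}

\title[Formal degrees for groups of classical type]{On the formal degrees of square-integrable representations of $p$-adic groups of classical type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the formal degree conjecture of Hiraga--Ichino--Ikeda for all inner forms of the symplectic and general spin groups over a $p$-adic field, for every $p$. This includes the quaternionic forms, for which the conjecture involves a representation of a non-abelian component group. We deduce a formula for the formal degrees of an arbitrary reductive group of classical type. It implies the conjecture for any local Langlands correspondence having the usual compatibility with the simply connected cover.
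\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Fix a finite extension $F$ of $\mathbb{Q}_p$ and a non-trivial additive character $\psi$ of $F$. Consider a connected reductive group $G$ over $F$, with split central torus $Z$, and give $Z\bs G$ the Haar measure $d_\psi$ of \cite{HII}. The \emph{formal degree} of an irreducible square-integrable representation $\pi$ is the number $d(\pi)>0$ such that
\[
\int_{Z\bs G}\abs{\sprod{\pi(g)v}{v'}}^2\,d_\psi g=d(\pi)^{-1}\norm{v}^2\norm{v'}^2,\qquad v,v'\in\pi .
\]
Hiraga--Ichino--Ikeda \cite{HII} conjectured that
\begin{equation}\label{eq: HII}
d(\pi)=\frac{\dim\rho_\pi}{|S_\phi|}\,\abs{\gamma(0,\Ad\phi,\psi)} .
\end{equation}
Here $\phi$ is the $L$-parameter of $\pi$, the group $S_\phi$ is its centralizer in the dual group $\widehat G^\natural$ of $G/Z$, and $\Ad$ is the action on $\Lie\widehat G^\natural$. The position of $\pi$ in its packet is recorded by $\rho_\pi$, an irreducible representation of the corresponding subgroup of $\widehat G_{\mathrm{sc}}$ whose central character is prescribed by the inner form $G$.

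For odd special orthogonal groups \eqref{eq: HII} is the main result of Ichino--Lapid--Mao \cite{ILM}. Beuzart-Plessis proved it for unitary groups \cite{BP21} and for symplectic and even special orthogonal groups \cite{BP25}. In all these cases $G$ is a pure inner form of a quasi-split group and $\dim\rho_\pi=1$. These results do not reach the quaternionic inner forms, nor the representations of spin groups which do not come from orthogonal groups. We treat both.

\begin{theorem}\label{thm: main}
Let $G$ be any inner form of $\GSpin(2n+1)$, of $\Sp(2n)$, or of a quasi-split $\GSpin(2n)$. Let $\pi$ be an irreducible square-integrable representation of $G$ with parameter $\phi$, and let $k_o$ be the number of odd-dimensional irreducible summands of $\phi$ in the standard representation. Then
\[
d(\pi)=\frac{m_\phi}{|S_\phi|}\abs{\gamma(0,\Ad\phi,\psi)},\qquad
m_\phi=\begin{cases}2^{\lfloor (k_o-1)/2\rfloor}&\text{if $G$ is quaternionic and $k_o>0$,}\\ 1&\text{otherwise.}\end{cases}
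\]
Every irreducible representation $\rho$ with the prescribed central character has dimension $m_\phi$. Thus \eqref{eq: HII} holds for $G$, however the members of a packet are labelled.
\end{theorem}

In \S\ref{s: par} we define the parameter of $\pi$. For quasi-split groups it is the one constructed by M\oe glin \cite{Moe} using twisted endoscopy. For the other inner forms it is obtained by transferring stable characters. We show that it computes the Plancherel measures attached to $\pi$.

In \S\ref{s: tw} we move the character of $\pi$ to a twisted general linear group and compute, in absolute value, its inner product with every elliptic twisted character (Theorem \ref{thm: pairing}).

In \S\ref{s: main} we prove Theorem \ref{thm: main}. On the way we obtain a mass formula for symplectic and orthogonal representations of the Weil--Deligne group (Proposition \ref{prop: mass}).

In \S\ref{s: gen} we pass to all reductive groups whose simple factors are of type $A$, $B$, $C$ or $D$, triality forms excepted. We give a formula for all their formal degrees (Theorem \ref{thm: general}). In it the role of $\dim\rho_\pi$ is played by a coefficient of a stable character. We do not construct the representations $\rho_\pi$ in this generality, but we show that \eqref{eq: HII} follows from the standard properties required of them (Corollary \ref{cor: general}). Appendix \ref{app} contains a convergence estimate.

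Among other known cases of \eqref{eq: HII} we mention the inner forms of $\Sp(4)$ and $\operatorname{GSp}(4)$ \cite{Kak}, unipotent representations \cite{FOS}, regular and non-singular supercuspidal representations \cite{Sch,Oha}, constituents of principal series \cite{Ric}, and the group $G_2$ \cite{Tak}.

The proof rests on Parseval's identity. Wall \cite{Wall} parametrized isometries by sesquilinear forms, and his parametrization preserves elliptic inner products. The character of $\pi$, which has norm one, can therefore be expanded in elliptic twisted characters of an inner form of $\GL_{2n}$. Each coefficient turns out to be $d(\pi)$ times a quotient of $\gamma$-factors. So $d(\pi)^{-2}$ is an infinite sum which depends only on $\phi$. This sum splits into equal blocks indexed by subrepresentations of $\phi$. For a quaternionic group some blocks are missing, and this produces $\dim\rho_\pi$. No internal parametrization of the packets of these groups is needed.

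The link between this pairing of characters and residues of intertwining operators was discovered by Shahidi \cite{Sha95} and Goldberg--Shahidi \cite{GS} for supercuspidal representations; see also \cite{Spa,Li}. Residues of this kind were applied to formal degrees in \cite[\S8]{HII}. The idea of reaching non-discrete representations of the general linear group by integrating against its Plancherel measure is due to Beuzart-Plessis \cite{BP21,BP25}, and Proposition \ref{prop: spec} is a variant of his spectral limit.

The endoscopic classification of \cite{Art13} and its unitary analogue are used only for groups of type $C$, for representations which come from even special orthogonal groups, and for unitary groups in \S\ref{s: gen}. In those cases our results have the same prerequisites as \cite{BP21,BP25}.

\subsection*{Notation}
Let $\varpi$ be a uniformizer of $F$, $q$ the order of the residue field, and $\WD_F=W_F\times\SL(2,\C)$. Write $[a]$ for the $a$-dimensional irreducible representation of $\SL(2,\C)$. For a representation $\xi$ of $\WD_F$ which is bounded on $W_F$, let $k(\xi)$ be its length, and let $\gamma^*(\xi)$ be the absolute value of the first non-zero Taylor coefficient of $\gamma(s,\xi,\psi)$ at $s=0$. Then $\gamma^*$ is multiplicative in direct sums, and $\gamma^*(\xi)=\abs{\gamma(0,\xi,\psi)}$ if $\xi$ has no trivial summand.

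Algebraic groups and their groups of $F$-points are denoted alike. Reductive groups carry the measure $d_\psi$. For opposite parabolic subgroups $P=MU$ and $\bar P=M\bar U$ we normalize $du\,d\bar u$ so that the integration formula on $\bar UMU$ holds with constant one. The standard intertwining operators then define $\mu(\sigma)$ by $J_{\bar P|P}(\sigma)J_{P|\bar P}(\sigma)=\mu(\sigma)^{-1}$. With this normalization $\mu$ is the product of its rank one factors, and the Plancherel measure on the series induced from $\Irr_{\sqr}M$ is $\mu$ times that of $M$ \cite{Wal03}. We write $\Theta_\pi$ for the character of $\pi$, $\Xi$ for Harish-Chandra's spherical function, and $\varsigma\ge1$ for a logarithmic height.

We use freely that \eqref{eq: HII} holds for inner forms of $\GL_N$ and for the Steinberg representation $\St$ of any group \cite[\S3]{HII}.

Finally, $A\doteq B$ means $A=cB$, where $c>0$ may depend on the group and on auxiliary choices, but not on any representation, central character or test function.

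\section{Parameters and Plancherel measures}\label{s: par}

Let $\DD$ be either $F$ or the quaternion division algebra over $F$. Let $n\ge1$, and let $V$ be a non-degenerate space of one of the following types.
\begin{itemize}
\item[$(B)$] A quadratic space of dimension $2n+1$ over $F$.
\item[$(C)$] A symplectic space of dimension $2n$ over $F$, or a quaternionic hermitian space of dimension $n$.
\item[$(D)$] A quadratic space of dimension $2n$ over $F$ other than the hyperbolic plane, or a quaternionic skew-hermitian space of dimension $n$.
\end{itemize}
Let $\bar G$ be the identity component of the isometry group of $V$. In type $C$ put $G=\bar G$. In types $B$ and $D$ let $G=\GSpin(V)$, a central extension of $\bar G$ by $Z=F^*$. Up to a split torus, these are the groups of Theorem \ref{thm: main}. Put $G^+=\OO(V)$ if $V$ is quadratic of even dimension, and $G^+=\bar G$ otherwise. In types $C$ and $D$ the group $G^+$ contains every rational isometry of $V$.

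We consider representations on which $Z$ acts by a given unitary character $\chi$, with $\chi=1$ in type $C$. Call a bounded representation of $\WD_F$ \emph{elliptic} if it is multiplicity free and each irreducible summand $\xi$ satisfies $\xi\simeq\xi^\vee\otimes\chi$. Such a summand is \emph{symplectic} if $\chi\subset\wedge^2\xi$ and \emph{orthogonal} if $\chi\subset\Sym^2\xi$. An elliptic representation is symplectic or orthogonal if all its summands are, and we then put respectively
\[
\Ad\xi=\Sym^2\xi\otimes\chi^{-1}\qquad\text{or}\qquad\Ad\xi=\wedge^2\xi\otimes\chi^{-1}.
\]
Let $\Phi(G)$ be the set of elliptic $\phi$ which are
\begin{itemize}
\item symplectic of dimension $2n$, in type $B$;
\item orthogonal of dimension $2n+1$ with $\det\phi=1$, in type $C$;
\item orthogonal of dimension $2n$, with $\chi^{-n}\det\phi$ the discriminant character of $V$, in type $D$.
\end{itemize}
These are the square-integrable parameters of $G$. In type $D$ they are taken up to the outer automorphism, which does not affect \eqref{eq: HII}. Put $R\xi=\Sym^2\xi\otimes\chi^{-1}$ and $R'\xi=\wedge^2\xi\otimes\chi^{-1}$ in type $B$, and exchange the two definitions in types $C$ and $D$. Thus $\Ad\phi=R\phi$.

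We quote the following from M\oe glin \cite{Moe}. (The extension of elliptic character identities which is assumed there is proved in \cite[XI]{MW16}.)

\begin{theorem}[M\oe glin]\label{thm: moeglin}
Let $G$ be quasi-split with $\DD=F$. The square-integrable representations of $G$ are partitioned into non-empty finite $G^+$-stable sets $\Pi_\phi$, $\phi\in\Phi(G)$. The space of $G^+$-invariant stable elliptic virtual characters has a basis $(\Theta_\phi^{\mathrm{st}})$ such that $\Theta_\phi^{\mathrm{st}}$ has support $\Pi_\phi$ and transfers to the twisted character of the representation of the general linear group with parameter $\phi$. The parameter of $\pi$ is determined by its extended cuspidal support, that is, by the general linear part of its cuspidal support and the reducibility points of the remaining part.
\end{theorem}

The coefficients of $\Theta_\phi^{\mathrm{st}}$ are not computed in \cite{Moe}, and for general spin groups we make no assumption about them.

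Let $X$ be a right $\DD$-space with dual $X^*$, and let $H$ be the group attached to $X\oplus V\oplus X^*$ as $G$ is attached to $V$. The stabilizer $P=MU$ of $X$ has $M=L\times G$ with $L=\GL(X)$. In types $B$ and $D$ we choose the splitting for which the spinor norm restricts to $\Nrd$ on $L$. A tempered representation $\tau$ of $L$ has a parameter $\phi_\tau$, defined through the Jacquet--Langlands correspondence. If $\DD\ne F$, the irreducible summands which can occur in $\phi_\tau$ are exactly those of even dimension. We put $\tau^\theta=\tau^\vee\otimes(\chi\circ\Nrd)$. For square-integrable representations $\delta,\delta'$ of general linear groups over $\DD$ one has \cite{Sha90,AP}
\begin{equation}\label{eq: muGL}
\mu(\delta\boxtimes\delta')=\abs{\gamma(0,\phi_\delta\otimes\phi_{\delta'}^\vee,\psi)}^2 .
\end{equation}

\begin{proposition}\label{prop: mu}
For any $V$ and any $\pi\in\Irr_{\sqr}G$ there is a unique $\phi\in\Phi(G)$ such that $\pi$ occurs in the transfer to $G$ of $\Theta_\phi^{\mathrm{st}}$. For all $X$ and all $\delta\in\Irr_{\sqr}L$ it satisfies
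\begin{equation}\label{eq: mu}
\mu(\delta\boxtimes\pi)=\mu_\phi(\delta):=\abs{\gamma(0,\phi_\delta\otimes\phi^\vee,\psi)\,\gamma(0,R\phi_\delta,\psi)}^2,
\end{equation}
and this property also characterizes it.
\end{proposition}

We call $\phi$ the parameter of $\pi$. The proof follows Shahidi \cite[\S9]{Sha90}; see \cite{Cho,Var2} for related results on inner forms.

\begin{proof}
Suppose first that $G$ is as in Theorem \ref{thm: moeglin} and that $\pi\in\Pi_\phi$ is generic. By \cite[Corollary 3.6]{Sha90}, \eqref{eq: mu} holds with Langlands--Shahidi factors in place of Artin factors. For $R$ the two kinds of factors agree up to a root of unity \cite{Hen,She}. For the other factor, multiplicativity reduces us to supercuspidal $\pi$. Then the generic functorial transfer of $\pi$ has the same twisted $\gamma$-factors as $\pi$, and it is induced from the distinct supercuspidal representations whose reducibility point with $\pi$ is $1$ \cite{CKPSS,AS,ACS,HK}.\footnote{The equality of $\gamma$-factors comes from a comparison of global functional equations, which puts no bound on the rank of the twisting representation. For the torus $\GSpin(2)$ the transfer is automorphic induction.} The other reducibility points of a generic $\pi$ are $0$ or $\frac12$. So this transfer has parameter $\phi$, and \eqref{eq: mu} holds for $\pi$. Moreover every $\Pi_\phi$ has a generic member. Indeed, in a twisted endoscopic character identity, genericity of the twisted side implies that of the endoscopic side (\cite{Kon}, and \cite{Var} in general).

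Now let $G$ be arbitrary, and mark quasi-split inner forms with a star. Let $f$ and $f^*$ be cuspidal functions on $G$ and $G^*$ with the same stable orbital integrals. We claim that for all square-integrable $\delta_1,\dots,\delta_l$, $l\ge0$, with Jacquet--Langlands transfers $\delta_i^*$,
\begin{equation}\label{eq: stable}
\sum_{\pi}d(\pi)\Theta_\pi(f)\prod_i\mu(\delta_i\boxtimes\pi)
=\pm\sum_{\pi^*}d(\pi^*)\Theta_{\pi^*}(f^*)\prod_i\mu(\delta^*_i\boxtimes\pi^*).
\end{equation}
The sums run over square-integrable representations with central character $\chi$ on $Z$, and the sign is the Kottwitz sign of $G$.

To see this, let $M_1=L_1\times G$ be the Levi subgroup of a suitable $H$ which carries $\delta_1\boxtimes\dots\boxtimes\delta_l\boxtimes\pi$. Take matching cuspidal functions $f_1,f_1^*$ on $L_1,L_1^*$. By the trace Paley--Wiener theorem, the space of orbital integrals on $H$ is the direct sum, over classes of Levi subgroups, of the spaces of Weyl-invariant cuspidal orbital integrals. Transfer respects this grading \cite[Theorems 6.1 and 6.2]{Art96}. Hence the Weyl averages of $f_1\otimes f$ and $f_1^*\otimes f^*$ define matching functions on $H$ and $H^*$. Their values at $1$ agree up to the Kottwitz sign \cite{Kot}. Expand both values by the Plancherel formula, vary $f_1$, and translate $f$ by $Z$. This gives an equality of densities. Cancelling the common factors \eqref{eq: muGL} leaves \eqref{eq: stable}.

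Take $G=G^*$ and $f^*=0$. We see that the left side of \eqref{eq: stable} is stable in $f$. It is also $G^+$-invariant, so it is a locally finite combination of the $\Theta_\phi^{\mathrm{st}}$. Comparing $l=0$ with $l=1$ shows that $\Theta_\phi^{\mathrm{st}}$ is proportional to $\sum_{\Pi_\phi}d(\pi)\Theta_\pi$ and that $\mu(\delta\boxtimes\pi)$ is constant on $\Pi_\phi$. This proves \eqref{eq: mu} for $G^*$.

For general $G$ let $f$ be a pseudo-coefficient of $\pi$. Then \eqref{eq: stable} reads
\[
d(\pi)\prod_i\mu(\delta_i\boxtimes\pi)=\sum_\phi a_\phi\prod_i\mu_\phi(\delta_i),
\]
a finite sum in which $a_\phi$ is a non-zero multiple of $\Theta_\phi^{\mathrm{st}}(f^*)$. The functions $\mu_\phi$ are pairwise distinct, even when $\DD\ne F$. For if $\phi\ne\phi'$, their infinitesimal characters differ. Choose a bounded irreducible representation $\rho$ of $W_F$ and $x\in\R$, maximal for this $\rho$, such that $\rho\abs{\,\cdot\,}^x$ occurs in them with different multiplicities. For $\phi_\delta=\rho\abs{\,\cdot\,}^s\otimes[2]$, the rational continuation of $\mu_\phi/\mu_{\phi'}$ then has a zero or a pole at $s=x+\frac32$.

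By linear independence of the characters of a free commutative monoid, exactly one $a_\phi$ is non-zero, and \eqref{eq: mu} holds for that $\phi$.
\end{proof}

By \eqref{eq: mu}, twisting $\pi$ by a character of the spinor norm twists $\phi$ by the same character. The Steinberg representation has the principal parameter.

\section{Twisted general linear groups}\label{s: tw}

From now on $X$ is chosen so that $L$ is an inner form of $\GL_{2n}$. Let $Y$ be the set of isomorphisms $c:X^*\to X$, that is, of non-degenerate sesquilinear forms on $X^*$. Write $\dagger$ for adjoints. Each $c$ extends to an isometry of $X\oplus X^*$, acting on $X$ by $(c^\dagger)^{-1}$. This isometry lies in the identity component, because $2n$ is even.

Let $\tilde L$ be the preimage of $Y$ in $H$. It is a twisted space under $L\times Z$ which centralizes $G$, and conjugation by its elements takes $\tau\boxtimes\chi$ to $\tau^\theta\boxtimes\chi$. If $\tau\simeq\tau^\theta$ is irreducible and tempered, we fix a unitary extension $\tilde\tau$ of $\tau\boxtimes\chi$ to $\tilde L$ and denote its character by $\Theta_\tau$. We call $\tau$ elliptic if $\phi_\tau$ is.

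Transport the Haar measure of $L$ to a measure $dc$ on $Y$. Regular elliptic elements of $Y$ have compact stabilizers in $L$. So their orbits carry a quotient measure $d\gamma_Y=dc/da$, where $da$ is the measure on the whole of $L$. Define $d\gamma_G$ on the regular elliptic $G^+$-classes of $\bar G$ in the same way. Let $\HH$ be the Hilbert space of $L$-invariant, $\chi$-equivariant functions on the regular elliptic set of $\tilde L$ which are square-integrable for $d\gamma_Y$. The twisted local trace formula \cite[\S7]{MW18} gives the following facts.
\begin{itemize}
\item[(T1)] The $\Theta_\tau$ with $\tau$ elliptic form an orthogonal basis of $\HH$, and $\norm{\Theta_\tau}^2\doteq2^{k(\phi_\tau)}$. For the other tempered $\tau\simeq\tau^\theta$, the character $\Theta_\tau$ vanishes on the regular elliptic set.
\item[(T2)] Each elliptic $\tau$ has a pseudo-coefficient. This is a test function $f_\tau$ whose regular orbital integrals equal $\Theta_\tau$ on the elliptic set and vanish elsewhere.
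\end{itemize}
Here a test function is locally constant, $\chi$-equivariant and compactly supported modulo $Z$. The factor $2^{k(\phi_\tau)}$ is $\abs{\det(1-\theta)}$ on the split component of the inducing Levi subgroup. By (T2), $\int_Yf_\tau\overline E\,dc=\sprod{\Theta_\tau}{E}$ for any invariant, $\chi$-equivariant, locally integrable function $E$ whose restriction to the elliptic set lies in $\HH$.

The elements of $U$ are the matrices
\[
u(b,c)=\begin{pmatrix}1&-b^\dagger&c\\&1&b\\&&1\end{pmatrix},\qquad b:X^*\to V,\quad c:X^*\to X,\quad b^\dagger b=y(c):=-c-c^\dagger .
\]
If $c$ is invertible, then $u=\bar u_1m(u)\bar u_2$ with $\bar u_i\in\bar U$ and $m(u)=\tilde c\,g$. Here $\tilde c\in\tilde L$ lies over $c$, and $g\in G$ lies over
\[
\bar g=1+bc^{-1}b^\dagger .
\]
The pair $(\tilde c,g)$ is unique up to $(\tilde cz,z^{-1}g)$ with $z\in Z$, and $m$ commutes with conjugation by $L$ and $G^+$. Note that $\bar gb=-bc^{-1}c^\dagger$. Fix $w\in\tilde L$ and write $m(u)w=a(u)g(u)$ with $a(u)\in L$ and $g(u)\in G$. The measure $d^*u=\delta_P(a(u))^{-1/2}du$ is invariant under conjugation by $M$.

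Let $U'\subset U$ be the open set where $c$ and $y(c)$ are invertible, and $Y_V\subset Y$ its image. So $c\in Y_V$ when the form $y(c)$ is non-degenerate and embeds in $V$. By Witt's theorem $U'\to Y_V$ is a $G^+$-torsor. Put
\[
j(c)=\abs{\Nrd(c^{-1}y(c))}^{\kappa},\qquad \kappa=0,\ \tfrac12,\ -\tfrac12\quad\text{in types }B,\ C,\ D .
\]

\begin{lemma}\label{lem: wall}
\begin{enumerate}
\item On $U'$ we have $d^*u\doteq j(c)\,dc\,dx$, where $dx$ is the Haar measure along the fibres.
\item Up to null sets, $c\mapsto\bar g$ induces a bijection from the $L$-orbits in $Y_V$ to the $G^+$-classes in $\bar G$. It preserves ellipticity, and $j^2\,d\gamma_Y\doteq d\gamma_G$.
\item The Weyl discriminants satisfy $|D^G(\bar g)|\doteq j(c)^2|D^Y(c)|$.
\end{enumerate}
\end{lemma}

\begin{proof}
By equivariance, the map $b\mapsto y=b^\dagger b$ gives $db\doteq\abs{\Nrd y}^{\kappa'}dy\,dx$ for some $\kappa'$. Scaling $b$ shows that $\dim\{b\}=2\dim\{y\}+4n\kappa'$. The pair $(\dim\{b\},\dim\{y\})$ equals $(4n^2+2n,2n^2+n)$, $(4n^2,2n^2-n)$, $(4n^2,2n^2+n)$ in the three types, so $\kappa'=\kappa$. The power of $\abs{\Nrd c}$ in (1) is then forced by invariance.

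For (2), consider first types $C$ and $D$. Each orbit in $Y_V$ meets the slice where $b$ is a fixed isomorphism, which we use to identify $X^*$ and $X$ with $V$. The stabilizer of the slice in $L$ is $G^+$. On the slice $c=A-\frac12$ with $A\in\Lie\bar G$, and $\bar g=(A+\frac12)(A-\frac12)^{-1}$ is the Cayley transform of $A$. This gives the bijection, and it identifies stabilizers. Further
\[
d\gamma_Y\doteq\abs{\Nrd c}^{-2n}dA/dx,\qquad d\bar g\doteq\abs{\Nrd c}^{-2n-2\kappa}dA,\qquad j^2=\abs{\Nrd c}^{-2\kappa},
\]
which proves (2) in these types.

In type $B$ a generic $\bar g$ fixes a line. Its orthogonal complement $W$ has stabilizer $\OO(W)$ in $\bar G$, and $Y_V$ is the disjoint union of the sets $Y_W$. The Jacobian of conjugation gives $d\gamma_G=\abs{\det(1-\bar g|_W)}\,d\gamma_{\OO(W)}$. Since $\abs{\det(1-\bar g|_W)}=\abs{\det c^{-1}y(c)}$, the assertion follows from the computation in type $D$. The constant does not depend on $W$, since it is the absolute value of a ratio of differential forms which can be computed over $\bar F$.

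For (3), let $t_i^{\pm1}$, $1\le i\le n$, be the eigenvalues of $\bar g$ on the image of $b$, multiplied by $-1$ in type $C$. Then $D^Y(c)=2^n\prod_{i<j}(1-t_i^{\pm1}t_j^{\pm1})\prod_i(1-t_i^{\pm1})$, with all choices of signs. Compare this with the root system of $G$.
\end{proof}

Fix $\pi\in\Irr_{\sqr}G$ with parameter $\phi$. Define a function on $\tilde L$ by
\[
E_\pi(\tilde c)=j(c)\sum_u\overline{\Theta_\pi(g)} .
\]
Here $u$ runs over the $\bar G$-orbits in the fibre of $U'$ over $c$, and $m(u)=\tilde cg$. This function is invariant, $\chi$-equivariant and supported over $Y_V$. By Lemma \ref{lem: wall}(3) it is locally bounded by a multiple of $|D^Y|^{-1/2}$, so it is locally integrable. Square-integrable characters are orthonormal on the elliptic set \cite{Clo91}. Hence Lemma \ref{lem: wall}(2) gives
\begin{equation}\label{eq: norm}
\norm{E_\pi}^2\doteq e(\pi),
\end{equation}
where $e(\pi)\in\{1,2\}$ is the order of the stabilizer of $\pi$ in $G^+/\bar G$.

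Call an elliptic $\tau$ \emph{adapted} to $\phi$ if $\phi_\tau=\phi'\oplus\xi$, where $\phi'\subset\phi$ and $\xi$ has the type (symplectic or orthogonal) opposite to that of $\phi$. Put
\[
\lambda(\tau)=2^{-k(\xi)}\,\frac{\gamma^*(R'\phi_\tau)}{\gamma^*(\phi_\tau\otimes\phi^\vee)}
\]
if $\tau$ is adapted, and $\lambda(\tau)=0$ otherwise.

\begin{theorem}\label{thm: pairing}
For every elliptic $\tau$ we have $\abs{\sprod{\Theta_\tau}{E_\pi}}\doteq d(\pi)\,\lambda(\tau)\norm{\Theta_\tau}^2$.
\end{theorem}

We will compute one limit in two ways. Fix a smooth unit vector $v\in\pi$. For a $\chi$-equivariant function $f$ on $\tilde L$ put $\pi_f(u)=f(\tilde c)\pi(g)$. This does not depend on the factorization $m(u)=\tilde cg$. Let $f$ be a test function, let $z=\varpi\cdot1_X\in L$, and put $f^\natural(\tilde c)=\sum_{l\in\Z}f(z^{-l}\tilde cz^{l})$. Let $\Phi$ be the characteristic function of $\{\norm b\le1,\ \norm c\le1\}\subset U$, where $\norm{\cdot}$ is the maximum norm. For $s>0$ set
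\[
\mathcal Z(s)=\int_U\Phi(u)\sprod{\pi_{f^\natural}(u)v}{v}\abs{\Nrd a(u)}^s\,d^*u .
\]

This integral is built from intertwining operators. Let $\sigma$ be a representation of $M$ and $e'\in\sigma^\vee$. Let $\varphi\in\Ind_{\bar P}^H\sigma^\vee$ be supported on $\bar PU$, with $\varphi(u)=\Phi(u)e'$. The substitution $u\mapsto\bar u_2$ has Jacobian $\doteq\delta_P(a(u))^{-1}$, and therefore
\begin{equation}\label{eq: KS}
(J_{P|\bar P}\varphi)(w^{-1})\doteq\int_{\bar U}\varphi(w^{-1}\bar u)\,d\bar u\doteq\int_U\Phi(u)\,\sigma^\vee(m(u)w)^{-1}e'\,d^*u .
\end{equation}
Apply this to the positive spherical vector, and use the absolute convergence of intertwining operators for tempered data \cite[\S IV.2]{Wal03}. We get $\int\Phi(u)\,\Xi^M(m(u)w)\abs{\Nrd a(u)}^sd^*u<\infty$ for $s>0$. In particular $\mathcal Z(s)$ converges absolutely.

\begin{proposition}\label{prop: geom}
For every test function $f$,
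\[
\lim_{s\to0^+}s\mathcal Z(s)\doteq d(\pi)^{-1}\int_Yf\,\overline{E_\pi}\,dc .
\]
\end{proposition}

\begin{proof}
Conjugation by $z$ sends $(b,c)$ to $(\varpi b,\varpi^2c)$. Hence
\[
\mathcal Z(s)=\sum_lq^{-4nls}\int_U\Phi(z^luz^{-l})\sprod{\pi_f(u)v}{v}\abs{\Nrd a(u)}^sd^*u .
\]
In these integrals $c$ stays in a compact subset $\omega$ of $Y$. So the terms with $l\ll0$ vanish, $\abs{\Nrd a(u)}$ takes finitely many values, and for large $l$ the cut-off is just $\norm b\le q^l$. By Abel's theorem it suffices to find the limit as $l\to\infty$ of
\[
I_l=\int_{\norm b\le q^l}\sprod{\pi_f(u)v}{v}\,d^*u .
\]

In Appendix \ref{app} we construct a function $\beta(b)\ge0$ such that $\int_{\bar G}\beta(xb)\,dx=1$ on the part of $U'$ over $\omega$. We also partition its support into compact open balls $B$, on each of which $\beta$ and all the functions $b\mapsto\norm{xb}$, $x\in\bar G$, are constant. The operators $T_B=\int_{b\in B}\beta(b)\pi_f(u)\,d^*u$ have finite rank. With $b_B\in B$ we have
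\[
I_l=\sum_B\int_{\{x\in\bar G:\ \norm{xb_B}\le q^l\}}\sprod{\pi(x)T_B\pi(x)^{-1}v}{v}dx .
\]
We show in the appendix that
\begin{equation}\label{eq: conv}
\sum_B\int_{\bar G}\abs{\sprod{\pi(x)T_B\pi(x)^{-1}v}{v}}dx<\infty .
\end{equation}
By dominated convergence and Schur orthogonality, $I_l$ tends to
\[
d(\pi)^{-1}\sum_B\tr T_B=d(\pi)^{-1}\int_{U'}\beta(b)f(\tilde c)\Theta_\pi(g)\,d^*u .
\]
Now apply Lemma \ref{lem: wall}(1).
\end{proof}

\begin{proposition}\label{prop: spec}
If $f=f_\tau$ with $\tau$ elliptic, then $\abs{\lim_{s\to0^+}s\mathcal Z(s)}\doteq\lambda(\tau)\norm{\Theta_\tau}^2$.
\end{proposition}

\begin{proof}
The function $a\mapsto f^\natural(aw^{-1})$ on $L$ transforms under $z^2$ by $\chi(\varpi)^{2n}$. Let $\mathcal T$ be the set of tempered representations $\tau'$ of $L$ on which $z^2$ acts by this scalar, with its Plancherel measure $d\tau'$. It contains all $\theta$-invariant ones. Plancherel inversion and Fubini's theorem give
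\begin{equation}\label{eq: Zspec}
\mathcal Z(s)=\int_{\mathcal T}\tr\bigl(\mathcal B(\tau'\abs{\Nrd}^s)\hat f(\tau')\bigr)\,d\tau',
\end{equation}
where
\[
\hat f(\tau')=\int_Lf(aw^{-1})\tau'(a)^{-1}da,\qquad \mathcal B(\tau')=\int_U\Phi(u)\sprod{\pi(g(u))v}{v}\tau'(a(u))\,d^*u ,
\]
the second integral being taken weakly. As $\hat f$ has compact support, a partition of unity lets us study \eqref{eq: Zspec} near one point $\tau_0=\delta_1\times\dots\times\delta_k$ of $\mathcal T$, where the $\delta_i$ are square-integrable.

Put $N_i=\dim\phi_{\delta_i}$ and $\tau_x=\delta_1\abs{\Nrd}^{x_1}\times\dots\times\delta_k\abs{\Nrd}^{x_k}$. In \eqref{eq: Zspec} we have $x_i=s+\sqrt{-1}\,t_i$, where $t$ is real and small and $\sum N_it_i=0$.

\emph{Poles.} By \eqref{eq: KS}, the entries of $\mathcal B(\tau_x)$ are values of an intertwining operator on holomorphic sections. This operator is a product of rank one operators in the variables $x_i+x_j$ ($i<j$) and $x_i$. On the unitary axis each of these is a multiple of a unitary operator, of norm proportional to $\mu^{-1/2}$. By \eqref{eq: muGL} and \eqref{eq: mu} their poles at the origin are simple, and they occur for the linear forms
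\[
x_i+x_j\quad(\delta_i\simeq\delta_j^\theta),\qquad\qquad x_i\quad(\mu(\delta_i\boxtimes\pi)=0).
\]
We call these forms \emph{polar}. The second condition says that $\phi_{\delta_i}$ is either a summand of $\phi$, or elliptic of the opposite type. Thus $\mathcal B^\flat(x)=\mathcal B(\tau_x)\prod_{\ell\text{ polar}}\ell(x)$ is holomorphic near $0$. A \emph{matching} is a set of polar forms in which no variable occurs twice. It is \emph{perfect} if every variable occurs. We claim:
\begin{equation}\label{eq: scalar}
\text{if there is a perfect matching, then $\tau_0\simeq\tau_0^\theta$ and $\mathcal B^\flat(0)=\alpha\,\tilde\tau_0(w)$ with $\alpha\in\C$.}
\end{equation}
Indeed, by a theorem of Harish-Chandra and Silberger (see \cite[\S2]{Art93}), the reflections in roots where $\mu$ vanishes fix the inducing square-integrable representation, and the group they generate acts by scalars through the normalized intertwining operators. The product of the reflections in a perfect matching is represented in $\tilde LG$. So $\sigma=\tau_0\boxtimes\pi$ extends to a representation $\tilde\sigma$ of $\tilde LG$. Since $\sigma$ is irreducible, the regularized operator $J_{P|\bar P}$ followed by $\varphi'\mapsto\tilde\sigma^\vee(w)\varphi'(w^{-1}\,\cdot\,)$ is a multiple of the normalized operator attached to this product. Hence it is a scalar. Evaluating at $1$ and using \eqref{eq: KS} gives \eqref{eq: scalar}. Taking norms gives in addition
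\begin{equation}\label{eq: alpha}
\abs\alpha\doteq\lim_{x\to0}\ \mu(\tau_x\boxtimes\pi)^{-1/2}\prod_{\ell\text{ polar}}\abs{\ell(x)}\qquad(x\text{ imaginary}).
\end{equation}

\emph{A bound for the kernel.} By \eqref{eq: muGL}, the density of $d\tau'$ is bounded by a multiple of $\Delta(x)=\prod\abs{x_i-x_j}^2$, the product being over $i<j$ with $\delta_i\simeq\delta_j$. We claim that for bounded $x$
\begin{equation}\label{eq: kernel}
\Delta(x)\prod_{\ell\text{ polar}}\abs{\ell(x)}^{-1}\ll\sum_{\text{matchings }\mch}\ \prod_{\ell\in\mch}\abs{\ell(x)}^{-1}.
\end{equation}
Choose the polar form $\ell$ with $\abs{\ell(x)}$ smallest.
\begin{itemize}
\item Suppose $\ell=x_i$. Any other polar form involving $x_i$ is $x_i+x_h$ with $\delta_h\simeq\delta_i$, and $\abs{x_i-x_h}\le3\abs{x_i+x_h}$.
\item Suppose $\ell=x_i+x_j$. For a polar form $x_j+x_h$ with $h\ne i$ we have $\delta_h\simeq\delta_i$ and $\abs{x_i-x_h}\le2\abs{x_j+x_h}$. The same holds with $i$ and $j$ exchanged. If $x_i$ and $x_j$ are polar, then $\delta_i\simeq\delta_j$ and $\abs{x_i-x_j}^2\le9\abs{x_ix_j}$.
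\end{itemize}
In both cases, the other polar forms which share a variable with $\ell$ are absorbed by factors of $\Delta$ involving the variables of $\ell$. Deleting these variables and repeating proves \eqref{eq: kernel}.

For a matching $\mch$, consider the measure $s\prod_{\ell\in\mch}\abs{\ell(x)}^{-1}dt$ on a bounded part of the hyperplane $\sum N_it_i=0$. If $\mch$ is not perfect, its forms remain independent on the hyperplane, so the total mass is $O(s\abs{\log s}^k)$. If $\mch$ is perfect, the equation of the hyperplane is $\sum_{\ell\in\mch}N_\ell\,\ell(t)=0$ with $N_\ell>0$. The substitution $\ell(t)=sy_\ell$ then bounds the mass by a multiple of
\[
\int_{\sum N_\ell y_\ell=0}\ \prod_\ell(1+\abs{y_\ell})^{-1}dy .
\]
This is finite, as one sees by distributing the factor with the largest $\abs{y_\ell}$ among the others. So the mass stays bounded, and as $s\to0$ it concentrates on the subspace where all $\ell\in\mch$ vanish.

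\emph{Conclusion.} At a point $\tau'$ of such a subspace $\mch$ is still a perfect matching. By \eqref{eq: scalar} applied to $\tau'$, the continuous function $\tr(\mathcal B^\flat\hat f)$ is there a multiple of $\tr(\tilde\tau'(w)\hat f(\tau'))$. The absolute value of this trace is $|\int_Yf\,\overline{\Theta_{\tau'}}|$, which vanishes unless $\tau'=\tau$, by (T1) and (T2). Hence only a neighbourhood of $\tau_0=\tau$ contributes to $\lim s\mathcal Z(s)$.

For $\tau_0=\tau$ no form $x_i+x_j$ is polar. So a perfect matching exists exactly when all $x_i$ are polar, that is, when $\tau$ is adapted. Assume this. By \eqref{eq: muGL}, \eqref{eq: mu} and \eqref{eq: alpha},
\[
\abs\alpha^{-1}\doteq2^{k(\xi)}\gamma^*(\phi_\tau\otimes\phi^\vee)\gamma^*(R\phi_\tau).
\]
The power of $2$ arises because for a summand of $\xi$ the vanishing factor is $\gamma(2x_i,R\phi_{\delta_i},\psi)$.

The Plancherel measure on the unramified twists of $\delta_i$ is $d(\delta_i)$ times the measure on central characters dual to $d_\psi$. The latter is $N_i\gamma^*(1)\,dt_i/2\pi$. By \eqref{eq: HII} for $\delta_i$, the product is $\gamma^*(\phi_{\delta_i}\otimes\phi_{\delta_i}^\vee)\,dt_i/2\pi$. With \eqref{eq: muGL}, it follows that at the point $\tau$
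\[
d\tau'\doteq\gamma^*(\phi_\tau\otimes\phi_\tau^\vee)\,d't,\qquad d't=2\pi\,\boldsymbol\delta\Bigl(\sum N_it_i\Bigr)\prod_i\frac{dt_i}{2\pi},
\]
where $\boldsymbol\delta$ is the Dirac measure. Finally, by Fourier inversion,
\[
s\int\prod_i(s+\sqrt{-1}\,t_i)^{-1}d't=s\int_0^\infty\prod_ie^{-sN_iy}\,dy=\frac1{2n},
\]
which does not depend on $\tau$. So $\abs{\lim s\mathcal Z(s)}\doteq\abs\alpha\gamma^*(\phi_\tau\otimes\phi_\tau^\vee)\norm{\Theta_\tau}^2$. As $\phi_\tau\otimes\phi_\tau^\vee=R\phi_\tau\oplus R'\phi_\tau$, this is the assertion.
\end{proof}

Theorem \ref{thm: pairing} follows by comparing Propositions \ref{prop: geom} and \ref{prop: spec} for $f=f_\tau$.

\section{General spin and quaternionic unitary groups}\label{s: main}

For a symplectic or orthogonal elliptic representation $\phi$ of $\WD_F$, with $\chi=1$ if $\dim\phi$ is odd, put
\[
C(\phi)=\sum_\xi2^{-k(\phi)-k(\xi)}\abs{\frac{\gamma(0,\Ad\phi,\psi)\,\gamma(0,\Ad\xi,\psi)}{\gamma(0,\xi\otimes\phi^\vee,\psi)}}^2 .
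\]
The sum runs over the elliptic $\xi$ of the opposite type and of dimension $2\lfloor\frac12\dim\phi\rfloor$. In particular $C(0)=1$.

\begin{proposition}\label{prop: parseval}
If $\pi\in\Irr_{\sqr}G$ has parameter $\phi$, then
\begin{equation}\label{eq: parseval}
e(\pi)\doteq\frac{2^{k(\phi)}\,d(\pi)^2}{\abs{\gamma(0,\Ad\phi,\psi)}^2}\sum_{\phi=\phi'\oplus\phi''}C(\phi'').
\end{equation}
If $\DD=F$, then $\phi'$ runs over the subrepresentations of $\phi$ of even dimension. If $\DD\ne F$, it runs over those whose irreducible summands all have even dimension. The term indexed by $\phi'$ is the contribution to $\norm{E_\pi}^2$ of the adapted $\tau$ with $\phi_\tau=\phi'\oplus\xi$.
\end{proposition}

\begin{proof}
By \eqref{eq: norm}, (T1) and Theorem \ref{thm: pairing}, Parseval's identity reads
\[
e(\pi)\doteq d(\pi)^2\sum_\tau2^{k(\phi_\tau)}\lambda(\tau)^2 .
\]
In types $C$ and $D$ the representation $\xi$ is symplectic, so its summands have even dimension. This gives the stated range of $\phi'$, with no further condition on $\xi$. For $\phi_\tau=\phi'\oplus\xi$ we have
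\begin{align*}
R'\phi_\tau&=R'\phi'\oplus(\xi\otimes\phi'^\vee)\oplus\Ad\xi,\\
\phi_\tau\otimes\phi^\vee&=R'\phi'\oplus(\xi\otimes\phi'^\vee)\oplus\Ad\phi'\oplus(\phi'\otimes\phi''^\vee)\oplus(\xi\otimes\phi''^\vee),\\
\Ad\phi&=\Ad\phi'\oplus(\phi'\otimes\phi''^\vee)\oplus\Ad\phi'' .
\end{align*}
Therefore
\[
2^{k(\phi_\tau)}\lambda(\tau)^2=\frac{2^{k(\phi)}}{\gamma^*(\Ad\phi)^2}\cdot2^{-k(\phi'')-k(\xi)}\left(\frac{\gamma^*(\Ad\phi'')\gamma^*(\Ad\xi)}{\gamma^*(\xi\otimes\phi''^\vee)}\right)^2 .
\]
None of the representations on the right has a trivial summand. Summing over $\xi$ gives the result.
\end{proof}

The numbers $C(\phi'')$ do not involve $G$. We may therefore evaluate them using quasi-split groups.

\begin{proposition}\label{prop: mass}
We have $C(\phi)=1$ if $\dim\phi$ is even, and $C(\phi)=\frac12$ if $\dim\phi$ is odd.
\end{proposition}

\begin{proof}
Let $\DD=F$. We recall stable conjugacy in $Y$ \cite{Wal10}. A regular elliptic $c$ is an orthogonal sum of forms $\tr_{E_i/F}(a_ix\bar x')$, $1\le i\le t$, where each $E_i/F_i$ is a quadratic extension of fields containing $F$. Multiplying the $a_i$ by elements of $F_i^*$ makes the set of orbits in its stable class a torsor under $\prod F_i^*/N(E_i^*)=\{\pm1\}^t$. The stabilizer of $c$ is an anisotropic torus, so it fixes the lifts of $c$, and the same description holds in $\tilde L$. The measure $d\gamma_Y$ is invariant under stable conjugacy.

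Let $\epsilon$ be the product of the $t$ signs. Let $\HH^+\subset\HH$ consist of the functions which are constant on stable classes, and $\HH^-$ of those which transform by $\epsilon$. The transfer factor transforms trivially for the endoscopic group $\GSpin(2n+1)$, and by $\epsilon$ for the groups $\GSpin(2n)$. The norm map identifies the regular elliptic stable classes of $\tilde L$ with those of $\GSpin(2n+1)$. It also identifies them with the disjoint union of those of the quasi-split groups $\GSpin(2n)$, taken modulo the outer automorphism. Stable elliptic characters are dense in the $L^2$-space of elliptic stable classes \cite{Art96}. So Theorem \ref{thm: moeglin} shows that the $\Theta_\tau$ with $\phi_\tau$ symplectic form a basis of $\HH^+$, and those with $\phi_\tau$ orthogonal form a basis of $\HH^-$.

Suppose $\dim\phi=2n>0$. Then $\phi$ is the parameter of a representation $\pi$ of a quasi-split $G$ of type $B$ or $D$. (An orthogonal elliptic $\phi$ of dimension $2$ has $\det\phi\ne\chi$, so the hyperbolic plane does not arise.) Within a stable class the discriminant of the quadratic form $y(c)$ is constant, and its Hasse invariant transforms by $\epsilon$. Hence $Y_V$ meets each stable class in at most one orbit of $\ker\epsilon$. Since $E_\pi$ is supported over $Y_V$, its projections to $\HH^+$ and to $\HH^-$ have the same absolute value at every point. Their squared norms are the terms $\phi'=\phi$ and $\phi'=0$ of \eqref{eq: parseval}, in some order. Thus $C(\phi)=C(0)=1$.

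Suppose $\dim\phi=2n+1$. We use induction on $n$, the case $n=0$ being immediate. Twisting by a quadratic character does not change $C(\phi)$, so we may assume that $\phi$ is the parameter of a representation $\pi$ of $\Sp(2n)$. Put $k=k(\phi)$. By induction the sum in \eqref{eq: parseval} is
\[
\Sigma(\phi)=C(\phi)+\tfrac12(2^{k-1}-1).
\]
Here $Y_V$ has full measure in $Y$, and the bijection of Lemma \ref{lem: wall}(2) respects stable conjugacy. The packet of $\pi$ has $2^{k-1}$ members, and their sum is stable \cite{Art13}. So the stable projection of $\Theta_\pi$ has squared norm $2^{1-k}$. Looking at the projection of $E_\pi$ to $\HH^+$, we find $C(\phi)=2^{1-k}\Sigma(\phi)$. If $k>1$, this gives $C(\phi)=\frac12$ and $2^{-k}\Sigma(\phi)=\frac14$.

By \cite[Theorem 1.1]{BP25} we have $d(\pi)=2^{1-k}\abs{\gamma(0,\Ad\phi,\psi)}$. So \eqref{eq: parseval} shows that $2^{-k}\Sigma(\phi)$ depends only on $n$. Parameters with $k>1$ exist, for instance $(\eta_1\otimes[2n-1])\oplus\eta_2\oplus\eta_1\eta_2$ with $\eta_1,\eta_2$ distinct characters of order two. Hence $C(\phi)=\Sigma(\phi)=\frac12$ for $k=1$ as well.
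\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: main}]
Put $k=k(\phi)$. The group $S_\phi$ consists of the elements $s_{\phi'}$ which act by $-1$ on an even-dimensional subrepresentation $\phi'$ and by $1$ on its complement. So $|S_\phi|=2^k$ if $k_o=0$, and $|S_\phi|=2^{k-1}$ otherwise.

We first find the dimension of $\rho$. If $\DD=F$, then $\rho$ factors through the abelian group $S_\phi$. If $\DD\ne F$, then $\rho$ is a genuine representation of the preimage of $S_\phi$ in the complex spin group. There the commutator of lifts of $s_{\phi_1}$ and $s_{\phi_2}$ is $(-1)^{\dim(\phi_1\cap\phi_2)}$. The radical of this pairing consists of the $s_{\phi'}$ for which $\phi'$ contains all or none of the odd-dimensional summands. Its index is $1$ if $k_o=0$, it is $2^{k_o-1}$ if $k_o$ is odd, and it is $2^{k_o-2}$ otherwise. This index equals $(\dim\rho)^2$. Hence $\dim\rho=m_\phi$.

Let $r(\phi)$ be the number of terms in \eqref{eq: parseval}. Thus $r(\phi)=|S_\phi|$ if $\DD=F$, and $r(\phi)=2^{k-k_o}$ otherwise. The parity of $\dim\phi''$ depends only on the type of $G$, so Proposition \ref{prop: mass} gives
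\[
\frac{\abs{\gamma(0,\Ad\phi,\psi)}^2}{d(\pi)^2}\doteq\frac{2^k\,r(\phi)}{e(\pi)} .
\]
We compare the right side with $|S_\phi|^2/m_\phi^2$.
\begin{itemize}
\item In type $B$ both are $4^k$.
\item In type $C$ with $\DD=F$ they are $2^{2k-1}$ and $2^{2k-2}$. With $\DD\ne F$ they are $2^{2k-k_o}$ and $2^{2k-k_o-1}$.
\item In type $D$ with $\DD\neq F$ both are $2^{2k-k_o}$.
\end{itemize}
In these cases the formula of the theorem therefore holds up to a constant depending only on $G$. The Steinberg representation shows that the constant is $1$.

It remains to treat a quadratic space of even dimension. The same argument applies to all $\pi$ with $e(\pi)=2^k/|S_\phi|$. This condition holds for the Steinberg representation, where both sides are $2$. It also holds when $\chi(-1)=-1$, where both sides are $1$. Indeed, an outer automorphism multiplies the central element $e_1\cdots e_{2n}$ (the product of an orthogonal basis) by $-1\in Z$, so it moves $\pi$. Also $k_o=0$, because each summand $\phi_i$ satisfies $(\det\phi_i)^2=\chi^{\dim\phi_i}$. Finally, if $\chi(-1)=1$, then $\chi$ is a square. A twist of $\pi$ then factors through $\SO(V)$, and the formula is \cite[Theorem 1.1]{BP25}.
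\end{proof}

\section{Groups of classical type --- the general case}\label{s: gen}

Now let $G$ be a connected reductive group over $F$, and $G_{\mathrm{sc}}$ the simply connected cover of its derived group. We say that $G$ is of \emph{classical type} if $G_{\mathrm{sc}}$ is a product of Weil restrictions of absolutely almost simple groups $G_0$ of type $A$, $B$, $C$ or $D$, none of them a triality form. We begin by attaching a parameter and a multiplicity to each square-integrable representation of $G_{\mathrm{sc}}$.

Each $G_0$ is the derived group of a group $G_1$ which is an inner form of $\GL_N$, a unitary group, or a group as in Theorem \ref{thm: main}. Formula \eqref{eq: HII} holds for $G_1$ by \cite{HII}, \cite{BP21} and Theorem \ref{thm: main} respectively. We put $m_\phi=1$ in the first two cases. Let $\mathcal O$ be the group $\OO(2n,\C)/\SO(2n,\C)$ of outer automorphisms in type $D$, and the trivial group otherwise. Write $\mathcal O_\phi$ for the stabilizer of the class of a parameter $\phi$.

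For a square-integrable parameter $\phi_1$ of $G_1$, taken modulo $\mathcal O$, let $\phi_0$ be its image in ${}^LG_0$ and put
\[
\Sigma^+_{\phi_0}=m_{\phi_1}|\mathcal O_{\phi_1}|\sum_{\pi_1}\pi_1|_{G_0},
\]
where $\pi_1$ runs over the representations with parameter $\phi_1$. Parameters for $G_1$ are compatible with twisting by characters of $G_1/G_0$. Hence this sum depends only on $\phi_0$ modulo $\mathcal O$, and each $\pi_0\in\Irr_{\sqr}G_0$ occurs in exactly one such sum. We call $\phi_0$ the parameter of $\pi_0$, and we write $m(\pi_0)$ for the multiplicity of $\pi_0$ in $\Sigma^+_{\phi_0}$. These definitions extend to $G_{\mathrm{sc}}$ by taking products and using Shapiro's lemma.

For $\pi\in\Irr_{\sqr}G$, the pull-back of $\pi$ to $G_{\mathrm{sc}}$ is a finite sum of square-integrable representations. Let $l(\pi)$ be its length, $\pi_0$ a constituent, and $\phi_0$ the parameter of $\pi_0$. The adjoint representation of ${}^LG$ factors through ${}^LG_{\mathrm{sc}}$, and we write $\Ad_G\phi_0$ for its composite with $\phi_0$. Let $z_G$ be the order of the group of Galois invariants in the centre of $\widehat G^\natural$.

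\begin{theorem}\label{thm: general}
For every $G$ of classical type and every $\pi\in\Irr_{\sqr}G$,
\[
d(\pi)=\frac{l(\pi)\,m(\pi_0)}{z_G\,|\mathcal O_{\phi_0}|\,|S_{\phi_0}|}\abs{\gamma(0,\Ad_G\phi_0,\psi)} .
\]
\end{theorem}

\begin{proof}
The image of $G_{\mathrm{sc}}$ and the centre generate a normal subgroup of finite index in $G$. Schur orthogonality gives $d(\pi)\doteq l(\pi)d(\pi_0)$ (cf.~\cite[Lemma 13.2]{GI}), and hence
\[
d(\pi)/d(\St_G)=l(\pi)\,d(\pi_0)/d(\St_{G_{\mathrm{sc}}}).
\]
The theorem holds for Steinberg representations. So it holds for $G$ if and only if it holds for $G_{\mathrm{sc}}$. By inductivity of $\gamma$-factors it suffices to prove it for each $G_0$, and hence for $G=G_1$.

Let $\mathcal X(\pi)$ be the group of characters of $G$, trivial on $G_{\mathrm{sc}}$, which fix $\pi$. By Clifford theory its order is the dimension of the commutant of $G_{\mathrm{sc}}$ in $\pi$. So $\pi_0$ occurs in $\pi$ with multiplicity $|\mathcal X(\pi)|/l(\pi)$. Also, the irreducible representations of $G$ which contain $\pi_0$ are the twists of $\pi$. Thus, for any finite group of such characters $\mathcal X\supset\mathcal X(\pi)$,
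\begin{equation}\label{eq: clifford}
\text{$\pi_0$ has multiplicity $|\mathcal X|/l(\pi)$ in the sum of the $\mathcal X$-orbit of $\pi$.}
\end{equation}

Take for $\mathcal X$ the stabilizer of $\phi_1$ modulo $\mathcal O$. We get $l(\pi)m(\pi_0)=m_{\phi_1}|\mathcal O_{\phi_1}||\mathcal X|$. On the dual side, the centralizer of $\phi_0$ in $\widehat G_0\rtimes\mathcal O$ has order $|\mathcal O_{\phi_0}||S_{\phi_0}|$. It maps onto $\mathcal X$, by sending $s$ to the character $\eta$ with $s\phi_1s^{-1}=\phi_1\otimes\eta$. The kernel has order $|\mathcal O_{\phi_1}||S_{\phi_1}|/z_{G_1}$. So the fraction in the theorem equals $m_{\phi_1}/|S_{\phi_1}|$, and the assertion is \eqref{eq: HII} for $G_1$.
\end{proof}

Suppose now that a local Langlands correspondence is given for the square-integrable representations of $G$ and of $G_{\mathrm{sc}}$. Put $\Sigma_\phi=\sum_{\pi\in\Pi_\phi}(\dim\rho_\pi)\,\pi$. The following properties are among those expected of it.
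\begin{enumerate}
\item[(a)] $\Sigma_{\phi\otimes\eta}=\Sigma_\phi\otimes\eta$ for every unitary character $\eta$ of $G$ which is trivial on $G_{\mathrm{sc}}$.
\item[(b)] The pull-back of $\Sigma_\phi$ to $G_{\mathrm{sc}}$ is $\Sigma_{\phi_0}$, where $\phi_0$ is the image of $\phi$.
\item[(c)] On $G_{\mathrm{sc}}$ it refines the correspondence above: $\sum_{o\in\mathcal O}\Sigma_{o(\phi_0)}=\Sigma^+_{\phi_0}$.
\end{enumerate}

\begin{corollary}\label{cor: general}
Let $G$ be of classical type. Then \eqref{eq: HII} holds for every local Langlands correspondence which satisfies \textup{(a)}, \textup{(b)} and \textup{(c)}.
\end{corollary}

\begin{proof}
Let $\pi\in\Pi_\phi$, and let $\mathcal X$ be the group of characters $\eta$ with $\phi\otimes\eta\simeq\phi$. By (c), $m(\pi_0)=|\mathcal O_{\phi_0}|\dim\rho_{\pi_0}$. By (a), (b) and \eqref{eq: clifford}, $l(\pi)\dim\rho_{\pi_0}=|\mathcal X|\dim\rho_\pi$. As in the previous proof, $z_G|S_{\phi_0}|=|\mathcal X||S_\phi|$. Substitute these three relations in Theorem \ref{thm: general}.
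\end{proof}

\appendix

\section{A convergence estimate}\label{app}

We return to the notation of \S\ref{s: tw} and complete the proof of Proposition \ref{prop: geom}. Let $K_m$ be the principal congruence subgroups of $G$ for a matrix realization in which a maximal split torus is diagonal. Let $P_m$ be the orthogonal projection of $\pi$ onto its $K_m$-fixed vectors.

\begin{lemma}\label{lem: tail}
There is a constant $A$ such that, for all $d>0$, $m\ge1$ and $T\ge Am$,
\[
\int_{\{x\in\bar G:\ \varsigma(x)>T\}}\norm{P_m\pi(x)v}^2dx\ll_dq^{Am}T^{-d}.
\]
\end{lemma}

\begin{proof}
We may assume that $\bar G$ is not compact. Write $\bar G=\bigcup\Omega a\Omega$, where $\Omega$ is compact and $a$ runs over the lattice points of a closed Weyl chamber in the split torus. The factors in $\Omega$ change $m$ by a bounded amount and replace $v$ by one of finitely many vectors. So it suffices to show that
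\[
\vol(\Omega a\Omega)\norm{P_m\pi(a)v}^2\ll_dq^{O(m)}\varsigma(a)^{-d}
\]
when $\varsigma(a)$ exceeds a large multiple of $m$.

Let $N$ be the unipotent radical of the minimal parabolic subgroup for which $u\mapsto a^{-1}ua$ is expanding, and put $N'=a^{-1}(K_m\cap N)a$. Then $\vol N'\ge q^{-O(m)}\vol(\Omega a\Omega)$, and
\[
\norm{P_m\pi(a)v}^2\le\frac1{\vol N'}\int_{N'}\sprod{\pi(u)v}{v}du .
\]
Choose the simple root which is expanded most, and let $N_1\subset N$ be the radical of the corresponding maximal parabolic subgroup. Then $N'$ contains every $u\in N_1$ with $\varsigma(u)$ less than a fixed positive multiple of $\varsigma(a)$. Since $N'$ is the product of its intersections with $N_1$ and with the Levi subgroup, we get $\varsigma\gg\varsigma(a)$ on $N'N_1\smallsetminus N'$.

A matrix coefficient of $\pi$ is a cusp form in the Schwartz space \cite{HC}, so its integral over $N'N_1$ vanishes. The integral over $N'$ is therefore minus the integral over $N'N_1\smallsetminus N'$. This is $O_d(\varsigma(a)^{-d})$, because $\int_N\Xi\,\varsigma^{-d_0}<\infty$ for some $d_0$ \cite[Proposition II.4.5]{Wal03}.
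\end{proof}

\emph{Construction of $\beta$.} For $c\in\omega$ the form $y(c)$ is bounded. Diagonalize it by the Gram--Schmidt process, always using a largest pivot (a $2\times2$ block in the alternating case). The change of basis stays in a compact set. Up to scaling a basis vector there are only finitely many pivots. So $y(c)=a^\dagger y_0a$, with $a$ bounded and $y_0$ in a finite set. Hence there is an $r_0$ such that every $\bar G$-orbit in $U'$ over $\omega$ contains a point with $\norm b\le r_0$. For $\norm b\le r_0$ with $b^\dagger b$ invertible, put
\[
\beta(b)=\vol\{x\in\bar G:\norm{xb}\le r_0\}^{-1},\qquad m=m(b)=\max\bigl(1,-\log_q|\Nrd b^\dagger b|\bigr),
\]
and put $\beta=0$ elsewhere. The function $\beta$ is bounded, since an open subgroup of $\bar G$ preserves the norm.

\emph{The balls.} For such $b$ and all $x\in\bar G$ we have
\begin{equation}\label{eq: xb}
\norm x\le q^{O(m)}\norm{xb}.
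\end{equation}
In types $C$ and $D$ this follows from $b^{-1}=y^{-1}b^\dagger$, where $y=b^\dagger b$. In type $B$ let $e$ be a vector of norm one orthogonal to the image of $b$. Then
\[
1=by^{-1}b^\dagger+ee^\dagger/(e^\dagger e),
\]
which shows that $|e^\dagger e|\ge q^{-O(m)}$. The same identity for $(xb,xe)$ gives $\norm{xe}\le q^{O(m)}\norm{xb}$. Multiplying the displayed identity by $x$ now gives \eqref{eq: xb}.

By \eqref{eq: xb} the volume which defines $\beta$ is finite. Also $\norm{xb'}=\norm{xb}$ for all $x$ as soon as $\norm{b'-b}\le q^{-A_1m}$, with $A_1$ large enough. We partition the support of $\beta$ into balls $B$ of this radius. The functions $m$, $\beta$ and $\norm{xb}$ are constant on each of them.

\emph{The level of $T_B$.} The morphism $u\mapsto\bar g$ is smooth on the affine variety $U'$, being an $L$-torsor over an open subset of $\bar G$. On the set where $b\in B$ and $c\in\omega$, any fixed regular function on $U'$ is bounded by $q^{O(m)}$. The maximal minors of the Jacobian generate the unit ideal, so at each point one of them has absolute value at least $q^{-O(m)}$. The density defining $T_B$ is constant on balls of radius $q^{-O(m)}$. By Hensel's lemma its direct image is, modulo $Z$, bi-invariant under $K_{m'}$ for some $m'=O(m)$. Thus $T_B=P_{m'}T_BP_{m'}$.

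\begin{proof}[Proof of \eqref{eq: conv}]
Fix a small $\varepsilon>0$. For a ball $B$ put $T=Am'+q^{\varepsilon m}$, and split the integral over $x$ at $\varsigma(x)=T$.

For $\varsigma(x)>T$ the integrand is at most $\norm{T_B}\,\|P_{m'}\pi(x)^{-1}v\|^2$. By Lemma \ref{lem: tail}, with $d$ large in terms of $\varepsilon$, its integral is $O(\norm{T_B})$ uniformly in $B$. Moreover $\sum_B\norm{T_B}\le\int\beta\abs f\,d^*u<\infty$.

The remaining part is at most
\[
\int_{U'}\beta(b)\abs{f(\tilde c)}\int_{\varsigma(x)\le T}\abs{\sprod{\pi(xgx^{-1})v}{v}}dx\,d^*u .
\]
For regular $\bar g$, each coset of its connected centralizer meets $\{\varsigma\le T\}$ in a set of volume $O(T^n)$. The eigenvalues of $\bar g$ are bounded, since $c\in\omega$. Harish-Chandra's estimate for orbital integrals of Schwartz functions \cite{HC,Clo91} therefore bounds the inner integral by a multiple of $T^n|D^G(\bar g)|^{-1/2-\varepsilon}$. By parts (1) and (3) of Lemma \ref{lem: wall}, the whole expression is
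\[
\ll\int_\omega\abs{\Nrd y(c)}^{-(n+1)\varepsilon}\,|D^Y(c)|^{-1/2-\varepsilon}\,dc .
\]
The function $|D^Y|^{-1/2-\varepsilon_0}$ is locally integrable for some $\varepsilon_0>0$ (Harish-Chandra; see \cite{Clo87} for the twisted case). So is a small negative power of $\abs{\Nrd y(c)}$. By H\"older's inequality the integral is finite for small $\varepsilon$.
\end{proof}

\begin{thebibliography}{CKPSS}

\bibitem[Art93]{Art93} J. Arthur, \emph{On elliptic tempered characters}, Acta Math. 171 (1993).
\bibitem[Art96]{Art96} J. Arthur, \emph{On local character relations}, Selecta Math. 2 (1996).
\bibitem[Art13]{Art13} J. Arthur, \emph{The endoscopic classification of representations}, AMS Colloq. Publ. 61, 2013.
\bibitem[ACS]{ACS} M. Asgari, J. W. Cogdell and F. Shahidi, \emph{Local transfer and reducibility of induced representations of $p$-adic groups of classical type}, arXiv:1412.6191.
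\bibitem[AS]{AS} M. Asgari and F. Shahidi, \emph{Image of functoriality for general spin groups}, Manuscripta Math. 144 (2014).
\bibitem[AP]{AP} A.-M. Aubert and R. Plymen, \emph{Plancherel measure for $\GL(n,F)$ and $\GL(m,D)$: explicit formulas and Bernstein decomposition}, J. Number Theory 112 (2005).
\bibitem[BP21]{BP21} R. Beuzart-Plessis, \emph{Plancherel formula for $\GL_n(F)\bs\GL_n(E)$ and applications to the Ichino--Ikeda and formal degree conjectures for unitary groups}, Invent. Math. 225 (2021).
\bibitem[BP25]{BP25} R. Beuzart-Plessis, \emph{The Hiraga--Ichino--Ikeda conjecture on formal degrees for classical groups}, arXiv:2508.08470.
\bibitem[Cho]{Cho} K. Choiy, \emph{Transfer of Plancherel measures for unitary supercuspidal representations between $p$-adic inner forms}, Canad. J. Math. 66 (2014).
\bibitem[Clo87]{Clo87} L. Clozel, \emph{Characters of non-connected, reductive $p$-adic groups}, Canad. J. Math. 39 (1987).
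\bibitem[Clo91]{Clo91} L. Clozel, \emph{Invariant harmonic analysis on the Schwartz space of a reductive $p$-adic group}, in Harmonic analysis on reductive groups, Progr. Math. 101, 1991.
\bibitem[CKPSS]{CKPSS} J. W. Cogdell, H. H. Kim, I. I. Piatetski-Shapiro and F. Shahidi, \emph{Functoriality for the classical groups}, Publ. Math. IH\'ES 99 (2004).
\bibitem[FOS]{FOS} Y. Feng, E. Opdam and M. Solleveld, \emph{On formal degrees of unipotent representations}, J. Inst. Math. Jussieu 21 (2022).
\bibitem[GI]{GI} W. T. Gan and A. Ichino, \emph{Formal degrees and local theta correspondence}, Invent. Math. 195 (2014).
\bibitem[GS]{GS} D. Goldberg and F. Shahidi, \emph{On the tempered spectrum of quasi-split classical groups}, Duke Math. J. 92 (1998).
\bibitem[HC]{HC} Harish-Chandra, \emph{Harmonic analysis on reductive $p$-adic groups}, Proc. Sympos. Pure Math. 26, 1973.
\bibitem[HK]{HK} V. Heiermann and Y. Kim, \emph{On the generic local Langlands correspondence for GSpin groups}, arXiv:1312.6482.
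\bibitem[Hen]{Hen} G. Henniart, \emph{Correspondance de Langlands et fonctions $L$ des carr\'es ext\'erieur et sym\'etrique}, IMRN (2010).
\bibitem[HII]{HII} K. Hiraga, A. Ichino and T. Ikeda, \emph{Formal degrees and adjoint $\gamma$-factors}, J. Amer. Math. Soc. 21 (2008), with a correction in the same volume.
\bibitem[ILM]{ILM} A. Ichino, E. Lapid and Z. Mao, \emph{On the formal degrees of square-integrable representations of odd special orthogonal and metaplectic groups}, Duke Math. J. 166 (2017).
\bibitem[Kak]{Kak} H. Kakuhama, \emph{Formal degrees and the local theta correspondence: the quaternionic case}, arXiv:2012.04219.
\bibitem[Kon]{Kon} T. Konno, \emph{Twisted endoscopy and the generic packet conjecture}, Israel J. Math. 129 (2002).
\bibitem[Kot]{Kot} R. Kottwitz, \emph{Tamagawa numbers}, Ann. of Math. 127 (1988).
\bibitem[Li]{Li} W.-W. Li, \emph{On a pairing of Goldberg--Shahidi for even orthogonal groups}, Represent. Theory 17 (2013).
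\bibitem[M\oe]{Moe} C. M\oe glin, \emph{Paquets stables des s\'eries discr\`etes accessibles par endoscopie tordue; leur param\`etre de Langlands}, Contemp. Math. 614 (2014); arXiv:1212.5433.
\bibitem[MW16]{MW16} C. M\oe glin and J.-L. Waldspurger, \emph{Stabilisation de la formule des traces tordue}, Progr. Math. 316--317, 2016.
\bibitem[MW18]{MW18} C. M\oe glin and J.-L. Waldspurger, \emph{La formule des traces locale tordue}, Mem. Amer. Math. Soc. 251 (2018).
\bibitem[Oha]{Oha} K. Ohara, \emph{On the formal degree conjecture for non-singular supercuspidal representations}, IMRN (2023).
\bibitem[Ric]{Ric} G. Ricci, \emph{Formal degree of principal series of quasi-split groups}, arXiv:2604.14823.
\bibitem[Sch]{Sch} D. Schwein, \emph{Formal degree of regular supercuspidals}, J. Eur. Math. Soc. 26 (2024).
\bibitem[Sha90]{Sha90} F. Shahidi, \emph{A proof of Langlands' conjecture on Plancherel measures; complementary series for $p$-adic groups}, Ann. of Math. 132 (1990).
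\bibitem[Sha95]{Sha95} F. Shahidi, \emph{The notion of norm and the representation theory of orthogonal groups}, Invent. Math. 119 (1995).
\bibitem[She]{She} D. She, \emph{Local Langlands correspondence for the twisted exterior and symmetric square $\epsilon$-factors of $\GL_n$}, Manuscripta Math.
\bibitem[Spa]{Spa} S. Spallone, \emph{Residues of intertwining operators for classical groups}, IMRN (2008).
\bibitem[Tak]{Tak} Y. Takanashi, \emph{On the Hiraga--Ichino--Ikeda conjecture on formal degrees for $G_2$}, arXiv:2609.19430, and \emph{Endoscopic description of the local Langlands correspondence for $G_2$}, arXiv:2609.19439.
\bibitem[Var1]{Var} S. Varma, \emph{On descent and the generic packet conjecture}, Forum Math. 29 (2017).
\bibitem[Var2]{Var2} S. Varma, \emph{Some comments on the stable Bernstein center}, preprint.
\bibitem[Wal03]{Wal03} J.-L. Waldspurger, \emph{La formule de Plancherel pour les groupes $p$-adiques (d'apr\`es Harish-Chandra)}, J. Inst. Math. Jussieu 2 (2003).
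\bibitem[Wal10]{Wal10} J.-L. Waldspurger, \emph{Les facteurs de transfert pour les groupes classiques: un formulaire}, Manuscripta Math. 133 (2010).
\bibitem[Wall]{Wall} G. E. Wall, \emph{On the conjugacy classes in the unitary, symplectic and orthogonal groups}, J. Austral. Math. Soc. 3 (1963).

\end{thebibliography}

\end{document}
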